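\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\M}{\mathbf M}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\nn}[1]{[\![#1]\!]}

\begin{document}

\title{On mass-minimizing cycles without leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimension one and in codimension one, a cycle of least mass in a real homology class is a superposition of minimal submanifolds. We show that this fails in every other degree, and that it can fail for an open set of metrics. Arbitrarily close to any flat metric on the $6$-torus there is an open set of metrics with the following property. For all classes in an open cone of $H_3(T^6;\R)$, the minimizer is unique and is a smooth nowhere vanishing form, and its only calibration calibrates no submanifold. On this cone the stable norm is smooth and strongly convex, so it has no corner at any rational class there.
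\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The stable norm of a real $k$-dimensional homology class of a closed Riemannian $n$-manifold is the least mass of a real cycle in the class. The least mass is attained \cite{F2}. For $k=1$ the minimizers are carried by laminations by geodesics \cite{Ma,B2}. For $k=n-1$ they are carried by laminations by minimal hypersurfaces, with the usual small singular set \cite{AB}. This is the basic structure theorem of Aubry--Mather theory; see \cite{B1} for a survey.

The problem treated here is whether minimizers are still made of leaves when $2\le k\le n-2$, if not for all metrics then at least for generic ones. The answer to both questions is no. The paper has two parts. In the first the minimizers are smooth forms, and in the second they are supported on a fractal set.

Our main result is Theorem \ref{main}. Every $C^\infty$-neighborhood of a flat metric on $T^6$ contains a nonempty \emph{open} set of metrics for which, on an open cone of the $20$-dimensional space $H_3(T^6;\R)$,
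\begin{itemize}
\item each class has exactly one minimizer, given by a smooth nowhere vanishing closed $3$-form;
\item this minimizer has exactly one calibration, which is smooth and calibrates no piece of any submanifold;
\item the stable norm is smooth and strongly convex.
\end{itemize}
The same happens near the round product metric on $S^3\times S^3$. The last item is also unlike the classical theory. In codimension one, the stable norm of a torus is differentiable at a rational class only if the minimizers of that class foliate, and a small change of metric destroys such a foliation \cite{Se,CGN}.

The earlier results we know of point towards laminations or leave the question open. Bangert and Cui \cite{BC} proved in every degree that a \emph{simple} $C^1$ calibration of least comass in its class calibrates a lamination. Our calibrations are smooth and of least comass, so simplicity cannot be dropped, even generically. Zworski \cite{Zw} found normal currents that do not decompose into integral ones, with no requirement of minimality. Liu \cite{Liu} found open sets of metrics in which the integral minimizer of a class is not calibrated. In the metrics he constructs, a multiple of the class is represented by a calibrated submanifold, so the real class still has a laminar minimizer. Nguyen \cite{Ng} proved that Diophantine minimal foliations persist, and are calibrated, in any codimension.

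The proof uses the fact, exploited by Hitchin \cite{Hi}, that sums of two transverse simple $3$-forms make up an open subset of $\Lambda^3\R^6$. We first write down a closed form of this kind whose two plane fields are as far from integrable as possible. We then look for a metric in which it is calibrated. For one plane at each point this is done by the linear algebra of Harvey and Lawson \cite{HL1}, as in \cite{Ta,Zh}. For two planes a scalar constraint is left over, and we meet it by solving an elliptic equation (\S\ref{adapt}). Finally we show that the whole picture survives any small change of the metric and of the class (Theorem \ref{stab}). The Euler--Lagrange equation of mass is never elliptic here. Non-integrability makes it subelliptic, which is enough for the Nash--Moser theorem.

In the second part we use sets of Wermer's type \cite{We} to give minimizers without leaves for all $2\le k\le n-2$ (Theorem \ref{all}). These are individual metrics. We obtain open sets of metrics only for $(k,n)=(3,6)$.

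\section{Preliminaries}

Throughout, $M$ is closed, connected and oriented, and all metrics are smooth. We refer to \cite{F1} for currents and to \cite{HL2} for calibrations.

\begin{defn}
The \textbf{comass} of a $k$-form at a point is its maximum on the unit simple $k$-vectors. The dual norm on $k$-vectors is the \textbf{mass}. A current $T$ of finite mass is written $\vec T\,\|T\|$, with $\vec T$ of mass one, and $\M(T)=\|T\|(M)$. The \textbf{stable norm} $\|h\|_g$ of $h\in H_k(M;\R)$ is the least value of $\M$ on the real cycles in $h$.
\end{defn}

\begin{defn}
A \textbf{calibration} is a closed form $\phi$ of comass at most one. It \textbf{calibrates} a current $T$ if $\phi(\vec T)=1$ holds $\|T\|$-almost everywhere.
\end{defn}

\begin{thm}[\cite{HL2}]\label{ftc}
If a smooth calibration $\phi$ calibrates a cycle $T$, then $T$ has least mass in its real homology class, and $\phi$ calibrates every other minimizer in that class.
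\end{thm}

\begin{defn}
A cycle $T$ is \textbf{laminar} on an open set $O$ if, on $O$,
\[
T=\int R_\lambda\,d\lambda,\qquad \|T\|=\int\|R_\lambda\|\,d\lambda
\]
for a measurable family of locally integral currents $R_\lambda$ without boundary in $O$. It is \textbf{nowhere laminar} if this happens for no open set that meets its support.
\end{defn}

The current of an oriented measured lamination is laminar in each chart. The definition also allows leaves that are singular or cross each other.

\begin{rem}\label{noleaf}
Suppose that a smooth calibration $\phi$ calibrates $T$ but no $C^1$ submanifold. Then $T$ is nowhere laminar. Indeed, almost every $R_\lambda$ would be calibrated by $\phi$, hence locally area-minimizing. A nonzero such current has regular points \cite[5.3.16]{F1}.
\end{rem}

We shall need the following form of the Nash--Moser theorem.

\begin{thm}[{\cite[III.1.1.1 and II.3.1.1]{Ha}}]\label{NM}
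Let $P$ be a smooth tame map from an open subset $U$ of a tame Fr\'echet space to a tame Fr\'echet space. Suppose that $DP(x)$ is invertible for every $x\in U$, and that $(x,y)\mapsto DP(x)^{-1}y$ is continuous and tame. Then $P$ is locally invertible, with smooth local inverses.
\end{thm}

\section{Smooth case}

In this section $\dim M=6$. A $3$-form $\sigma$ defines the current $T_\sigma(\psi)=\int\psi\wedge\sigma$, which is a cycle exactly when $d\sigma=0$. Given a metric $g$, we attach to $\sigma$ the $3$-vector $\vec\sigma$ with $\psi\wedge\sigma=\psi(\vec\sigma)\vol_g$. If $\sigma\ne0$ is simple, then so is $\vec\sigma$, it spans $\ker\sigma$, and $|\vec\sigma|=|\sigma|$.

\subsection{Properties of split forms}

We work first at a single point. A $3$-form $\tau$ is \textbf{split} if $\tau=\tau_1+\tau_2$ with $\tau_i$ simple and $\tau_1\wedge\tau_2\neq0$. The summands are unique \cite{Hi}, and the orientation orders them. Put $D_i=\ker\tau_i$ and
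\[
\Lambda^{p,q}=\Lambda^pD_1^*\otimes\Lambda^qD_2^*,\qquad E=\Lambda^{2,1}\oplus\Lambda^{1,2}.
\]
Then $\tau_1\in\Lambda^{0,3}$, $\tau_2\in\Lambda^{3,0}$, and $E$ is the set of $3$-forms whose wedge products with $\tau_1$ and $\tau_2$ vanish. The cone of simple forms has tangent space $\Lambda^{0,3}\oplus\Lambda^{1,2}$ at $\tau_1$ and $\Lambda^{3,0}\oplus\Lambda^{2,1}$ at $\tau_2$. These are complementary. Hence the split forms are an open set on which $\tau_1$ and $\tau_2$ depend smoothly on $\tau$.

Define a $6$-form $m$, a $3$-form $\Phi$ and an endomorphism $K$ of $\Lambda^3$ by
\[
m(g,\tau)=(|\tau_1|_g+|\tau_2|_g)\vol_g,\qquad
\Phi(g,\tau)\wedge\sigma=D_\tau m(\sigma),\qquad K=D_\tau\Phi .
\]
Let $\xi_i=\vec\tau_i/|\vec\tau_i|$. On the tangent space of the simple cone at $\xi_i$, the form $\Phi$ is the differential of the norm $|\cdot|_g$. So $\Phi$ is the unique $3$-form which, as a function on the Grassmannian of unit simple $3$-vectors, has $\xi_1$ and $\xi_2$ as critical points with value one. In particular $\Phi$ depends only on $g$ and the two oriented planes.

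\begin{defn}
The pair $(g,\tau)$ is \textbf{regular} if $\xi_1$ and $\xi_2$ are the only maximum points of $\Phi$ on the Grassmannian and both are nondegenerate.
\end{defn}

Forms with exactly two maximum planes appear in the classification of calibrations on $\R^6$ \cite{DH,Mo}. We need only the following.

\begin{lem}\label{reg}
Regularity is an open condition, and it holds when $D_1\perp D_2$. For a regular pair:
\begin{enumerate}
\item $\Phi$ has comass one, and $m/\vol_g$ equals the mass norm near $\tau$;
\item $K\tau_1=K\tau_2=0$, $K$ takes values in $E$, and $Ke\wedge e>0$ for $0\neq e\in E$.
\end{enumerate}
\end{lem}

\begin{proof}
After a small change of $(g,\tau)$, the function $\Phi$ has exactly one critical point near each old maximum. These are nondegenerate local maxima, and they are the new $\xi_1,\xi_2$. Both have value one, and $\Phi<1$ elsewhere by compactness. This proves openness.

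If $D_1\perp D_2$, then $\Phi=e^{123}+e^{456}$ in an orthonormal basis. On a plane making principal angles $\theta_j$ with $D_1$ it is at most
\[
\textstyle\prod\cos\theta_j+\prod\sin\theta_j\le\cos(\theta_1-\theta_2)\max(\cos\theta_3,\sin\theta_3).
\]
So the value one is reached only at $\xi_1$ and $\xi_2$. On the graph of $A:D_1\to D_2$ the value is $(1+\det A)\det(1+A^TA)^{-1/2}=1-\frac12|A|^2+O(|A|^3)$. Thus $\xi_1$ is nondegenerate, and likewise $\xi_2$.

For a regular pair the mass of $\vec\tau$ lies between $\Phi(\vec\tau)$ and $|\vec\tau_1|+|\vec\tau_2|$, and these are equal. With openness this gives (1). Hence the symmetric form $K\sigma\wedge\sigma'=D^2_\tau m(\sigma,\sigma')$ is positive semidefinite. Rescaling $\tau_i$ does not change $\Phi$, so $K\tau_i=0$. By symmetry $K$ takes values in $E$. Finally, nondegenerate critical points depend smoothly on $\Phi$. So if $K\sigma=0$, then $\xi_1$ and $\xi_2$ are stationary in the direction $\sigma$, which means that $\sigma$ is a combination of $\tau_1$ and $\tau_2$.
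\end{proof}

\subsection{Twisted forms}

Now let $\tau$ be a closed form on $M$ that is split at every point. Since $\tau_1$ is simple, $d\tau_1\in\Lambda^{2,2}\oplus\Lambda^{1,3}$. Similarly $d\tau_2\in\Lambda^{2,2}\oplus\Lambda^{3,1}$. Therefore $d\tau_1=-d\tau_2$ has type $(2,2)$.

\begin{defn}
The form $\tau$ is \textbf{twisted} if $d\tau_1$ is a nondegenerate pairing of $\Lambda^2D_1$ with $\Lambda^2D_2$ at every point.
\end{defn}

For sections $Y,Y'$ of $D_1$ we have $d\tau_1(Y,Y',\cdot,\cdot)=-\tau_1([Y,Y'],\cdot,\cdot)$. So $\tau$ is twisted if and only if $D_1+[D_1,D_1]=TM$, and if and only if $D_2+[D_2,D_2]=TM$.

Write any $3$-form as $\sigma=v_1\tau_1+v_2\tau_2+e$ with $e\in E$. Comparing types gives
\begin{equation}\label{H}
(d\sigma)^{1,3}=(dv_1)^{1,0}\wedge\tau_1+(de)^{1,3},\qquad
(d\sigma)^{3,1}=(dv_2)^{0,1}\wedge\tau_2+(de)^{3,1}.
\end{equation}
Thus $d\sigma$ and $de$ determine the derivatives of $v_i$ along $D_i$.

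\begin{lem}\label{rigid}
Let $\tau$ be twisted, and let $\sigma=v_1\tau_1+v_2\tau_2$, where the $v_i$ are distributions on a connected open set.
\begin{enumerate}
\item If $d\sigma=0$, then $\sigma$ is a constant multiple of $\tau$.
\item If $\sigma$ and $d\sigma$ have measure coefficients, then the $v_i$ are absolutely continuous.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{H}, $v_i$ is annihilated by the sections of $D_i$, hence by their brackets. So it is constant. Then $0=d\sigma=(v_1-v_2)d\tau_1$ gives $v_1=v_2$.

(2) Let $\mu$ be the product of $v_1$, a volume form, and a cutoff function with small support. Take compactly supported sections $Y_1,Y_2,Y_3$ of $D_1$ that form a frame of $D_1$ near the support of $\mu$. By \eqref{H} the Lie derivatives $L_{Y_a}\mu$ are finite measures. Hence the time $t$ flow of $Y_a$ moves $\mu$ by at most $C|t|$ in total variation.

For small $\epsilon>0$ consider the three fields $Y_a$ together with
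\[
(\exp\epsilon Y_a)_*Y_b=Y_b-\epsilon[Y_a,Y_b]+O(\epsilon^2),\qquad a<b .
\]
These six fields form a frame of $TM$ near the support of $\mu$. The time $t$ flow of each moves $\mu$ by at most $C(\epsilon+|t|)$, with $C$ independent of $\epsilon$. Let $\Psi_t$, $t\in\R^6$, be the composition of the six flows. Choose $r\le\epsilon$ so small that $t\mapsto\Psi_t(x)$ is a local diffeomorphism on $[-r,r]^6$ for every $x$ in the support. The average of $(\Psi_t)_*\mu$ over this cube is absolutely continuous, and it is within $C'\epsilon$ of $\mu$. Letting $\epsilon\to0$ shows that $\mu$ has no singular part. The same argument applies to $v_2$.
\end{proof}

\begin{defn}
A \textbf{twisted critical pair} $(g,\tau)$ on $M$ consists of a metric and a closed twisted form, regular at every point, such that $d\Phi(g,\tau)=0$.
\end{defn}

For such a pair, $\Phi$ is a calibration and it calibrates $T_\tau$. In particular $\int\Phi\wedge\tau>0$, so $\tau$ is not exact.

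\subsection{Adapting the metric}\label{adapt}

Fix a Euclidean metric $g_0$ on $\R^6$. Consider planes $D_1,D_2$ with orthonormal bases $p_j$ and $q_j$ such that
\begin{equation}\label{angles}
\langle p_i,q_j\rangle=c_j\delta_{ij},\qquad 0<c_1<c_2<c_3<1 .
\end{equation}
Let $\tau_0$ be a split form whose oriented planes are $\xi_1=p_1\wedge p_2\wedge p_3$ and $\xi_2=q_1\wedge q_2\wedge q_3$. (The order of the two planes plays no role below.) Let $\xi_1^j$ be $\xi_1$ with $p_j$ replaced by $q_j$, and let $\xi_2^j$ be $\xi_2$ with $q_j$ replaced by $p_j$. Put
\[
\rho=\sum_{j}\frac{\xi_1^j-\xi_2^j}{c_j}-\xi_1+\xi_2 .
\]

\begin{lem}\label{rank}
The derivative of $g\mapsto\Phi(g,\tau_0)$ at $g_0$ has image $\{\psi:\psi(\rho)=0\}$. Moreover $\iota_\zeta\rho\ne0$ for every covector $\zeta\neq0$.
\end{lem}

\begin{proof}
Let $\dot\Phi$ be the derivative in the direction of a symmetric form $\gamma$. Differentiating the description of $\Phi$ as the differential of the norm gives $\dot\Phi(\xi_1)=\frac12\sum\gamma(p_j,p_j)$. It also shows that $\dot\Phi$ takes the value $\gamma(p_j,u)$ on $\xi_1$ with $p_j$ replaced by a vector $u\perp D_1$. Taking $u=q_j-c_jp_j$ we find
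\[
\sum_j\frac{\dot\Phi(\xi_1^j)}{c_j}-\dot\Phi(\xi_1)=\sum_j\frac{\gamma(p_j,q_j)}{c_j}.
\]
The right side is symmetric in $p$ and $q$, so $\dot\Phi(\rho)=0$.

Suppose $\dot\Phi=0$. Then $\gamma$, viewed as an endomorphism, commutes with the orthogonal projections $P_i$ onto $D_i$, and it has trace zero on $D_1$. Since $P_1P_2p_j=c_j^2p_j$ with distinct $c_j$, we get $\gamma p_j=\gamma_jp_j$ with $\sum\gamma_j=0$. Since $P_2p_j=c_jq_j$, we also get $\gamma q_j=\gamma_jq_j$. So the kernel has dimension at most $2$, and the rank is at least $21-2=19$. This proves the first claim.

The coefficients of $p_2\wedge p_3$ and $q_2\wedge q_3$ in $\iota_\zeta\rho$ are $\zeta(q_1)/c_1-\zeta(p_1)$ and $\zeta(q_1)-\zeta(p_1)/c_1$. Because $c_1<1$, they vanish together only if $\zeta(p_1)=\zeta(q_1)=0$. The other two indices are treated in the same way.
\end{proof}

\begin{prop}\label{torus}
Every $C^\infty$-neighborhood of a flat metric $g_0$ on $T^6$ contains a metric that belongs to a twisted critical pair.
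\end{prop}

\begin{proof}
Rational planes are dense. So we can choose rational planes $D_1,D_2$ that satisfy \eqref{angles} and are so nearly orthogonal that the constant form $\tau_0$ above is regular for $g_0$ (Lemma \ref{reg}). Put $\phi_0=\Phi(g_0,\tau_0)$.

\emph{Step 1: the form.} We need three $1$-forms on a $3$-torus whose differentials are everywhere independent. By a theorem of Gromov \cite{Gr} they exist on any orientable $3$-manifold. On $(\R/2\pi\mathbb Z)^3$ they can be written down. Let
\[
\lambda=\cos2x_3\,dx_1+\sin2x_3\,dx_2,\qquad \lambda'=-\sin2x_3\,dx_1+\cos2x_3\,dx_2,
\]
and take $\sin x_1\,(dx_2-\lambda/2)$, $\cos x_1\,(dx_2-\lambda/2)$ and $\lambda'$. Their differentials span the same space as $(1-\frac12\sin2x_3)\,dx_1\wedge dx_2$, $dx_3\wedge\lambda'$ and $dx_3\wedge\lambda$, so they are independent.

Divide $T^6$ by the subtorus tangent to $D_2$, and pull such a triple back to forms $\alpha_a$ of type $(1,0)$. Divide by the subtorus tangent to $D_1$ to get forms $\beta_a$ of type $(0,1)$. Set
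\[
\tau_\epsilon=\tau_0+\epsilon\,d\sum_a\alpha_a\wedge\beta_a .
\]
This is closed, and it is split for small $\epsilon$. Its first summand is $(\tau_0)_1-\epsilon\sum\alpha_a\wedge d\beta_a+O(\epsilon^2)$, whose differential is $-\epsilon\sum d\alpha_a\wedge d\beta_a+O(\epsilon^2)$. Hence $\tau_\epsilon$ is twisted for all small $\epsilon\ne0$.

\emph{Step 2: the metric.} Let $\rho^*$ be the constant $3$-form dual to $\rho$ under $g_0$. Restrict the variation of $g$ to a complement of the kernel in Lemma \ref{rank}. The implicit function theorem then gives a smooth metric-valued function $G$ and a smooth real function $F$, defined near $(\tau_0,\phi_0)\in\Lambda^3\times\Lambda^3$, with
\begin{equation}\label{GF}
\Phi(G(\tau,\psi),\tau)=\psi-F(\tau,\psi)\rho^*.
\end{equation}
At $(\tau_0,\phi_0)$ we have $G=g_0$, $F=0$ and $D_\psi F(\dot\psi)=\dot\psi(\rho)/|\rho|^2$.

It is enough to find a closed $\psi$ for which $F(\tau_\epsilon,\psi)$ is constant on $T^6$. We therefore solve
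\begin{equation}\label{scalar}
F\big(\tau_\epsilon,\ \phi_0+d\iota_{\nabla f}\rho^*\big)=c
\end{equation}
for a function $f$ of mean zero and a number $c$. In orthonormal coordinates the linearization at $\epsilon=0$, $f=0$, $c=0$ is
\[
(f,c)\mapsto|\rho|^{-2}\sum_{a,b}\langle\iota_{\partial_a}\rho^*,\iota_{\partial_b}\rho^*\rangle\,\partial_a\partial_bf-c .
\]
The second order part has constant coefficients, and it is elliptic by Lemma \ref{rank}. So for each $l\geq0$ the linearization is an isomorphism from $C^{l+2,1/2}_{\mathrm{mean}\,0}\times\R$ to $C^{l,1/2}$. Hence \eqref{scalar} has a solution $f_\epsilon$ for small $\epsilon$. It is smooth by elliptic regularity, and it tends to zero in every $C^l$ as $\epsilon\to0$.

Put $\psi_\epsilon=\phi_0+d\iota_{\nabla f_\epsilon}\rho^*$ and $g_\epsilon=G(\tau_\epsilon,\psi_\epsilon)$. Then $g_\epsilon\to g_0$ smoothly, and $\Phi(g_\epsilon,\tau_\epsilon)$ is closed by \eqref{GF}. The pair is regular for small $\epsilon$ by Lemma \ref{reg}.
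\end{proof}

\subsection{The linearized equation}\label{lin}

Fix a twisted critical pair $a_0$ on $M$. Let $U$ be a small $C^4$-neighborhood of $a_0$ among the smooth pairs $a=(g,\tau)$ with $d\tau=0$. All its members are regular and twisted. Let $B^p$ be the space of smooth exact $p$-forms. We have to invert
\[
L_a:B^3\to B^4,\qquad L_a\sigma=d(K\sigma).
\]
Since $K$ has a kernel, this operator is not elliptic. We shall use elliptic regularization as in \cite{KN}.

Fix a volume form $\Omega$, Sobolev norms $\|\cdot\|_s$, and finitely many vector fields $V_\beta$ that span $TM$ everywhere. The letter $\cL$ denotes a product of Lie derivatives along the $V_\beta$. Put $|a|_s=1+\|a\|_{C^s}$. Constants implied by $\lesssim$ may depend on $s$, but not on $a\in U$ or on the parameter $\delta$ below.

For a fixed integer $s\ge2$ and $j\le s$, abbreviate
\[
\nn u_j=\|u\|_j+|a|_{s+2}\|u\|_0 .
\]
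A \emph{coefficient} is a tensor $b$ that is a smooth function of the point and of the $1$-jet of $a$. The Leibniz rule and the usual interpolation inequalities \cite[II.2.2]{Ha} give, for $\cL$ of length $1\le j\le s$,
\begin{equation}\label{moser}
\|bu\|_j\lesssim\nn u_j,\qquad
\|[\cL,b]u\|_0\lesssim\nn u_{j-1},\qquad
\|[\cL,b]u\|_1\lesssim\nn u_{j}.
\end{equation}

The first lemma is the simplest case of H\"ormander's estimate \cite{Ho}, in a form that involves only integer orders.

\begin{lem}\label{horm}
Let $Y_\alpha$ be the components of the $V_\alpha$ in $D_1$ (or in $D_2$), and write $Yv=(Y_\alpha v)_\alpha$. Then $\|dv\|_0^2\lesssim\|Yv\|_0\|Yv\|_1$ for all smooth functions $v$.
\end{lem}

\begin{proof}
Since $\tau$ is twisted, $V_\beta=\sum b_\alpha Y_\alpha+\sum b_{\alpha\gamma}[Y_\alpha,Y_\gamma]$ with coefficients $b$. So $\|V_\beta v\|_0^2$ is a sum of terms $\int V_\beta v\cdot bY_\alpha v$ and $\int V_\beta v\cdot bY_\alpha Y_\gamma v$. In a term of the second kind, integrate $Y_\alpha$ by parts and use $Y_\alpha V_\beta v=V_\beta Y_\alpha v+[Y_\alpha,V_\beta]v$. This gives $\|dv\|_0^2\lesssim(\|Yv\|_1+\|dv\|_0)\|Yv\|_0$, and the claim follows.
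\end{proof}

Let $\tau_i^\sharp$ be the combinations of $\tau_1,\tau_2$ with $\tau_i^\sharp\wedge\tau_j=\delta_{ij}\Omega$. For $\sigma=\sum v_i\tau_i+e$ and $0\le\delta\le1$ put
\[
K_\delta\sigma=Ke+\delta\sum v_i\tau_i^\sharp,\qquad\text{so that}\qquad
K_\delta\sigma\wedge\sigma=Ke\wedge e+\delta|v|^2\Omega .
\]

\begin{lem}\label{high}
Suppose that $\sigma\in B^3$, that $\eta$ is a smooth $3$-form, and that $K_\delta\sigma-\eta$ is closed. Then for every $s\ge2$
\[
\|\sigma\|_{s-1}\lesssim\|\eta\|_{s+1}+|a|_{s+2}\|\sigma\|_0 .
\]
\end{lem}

\begin{proof}
Lie derivatives preserve closed forms and exact forms. So for $\cL$ of length $s$,
\begin{equation}\label{id}
\int\cL\Big(Ke+\delta\sum v_i\tau_i^\sharp\Big)\wedge\cL\Big(e+\sum v_i\tau_i\Big)=\int\cL\eta\wedge\cL\sigma .
\end{equation}

We start with the diagonal terms on the left. Let $\pi$ be the projection onto $E$. Then $K\cL e\wedge\cL e\ge c|\pi\cL e|^2\Omega$ by Lemma \ref{reg}, and $\pi\cL e=\cL e-[\cL,\pi]e$. With \eqref{moser} we get
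\begin{align*}
\int\cL(Ke)\wedge\cL e&\ge c\|\cL e\|_0^2-C\nn e_s\nn e_{s-1},\\
\int\cL\Big(\sum v_i\tau_i^\sharp\Big)\wedge\cL\Big(\sum v_i\tau_i\Big)&\ge c\|\cL v\|_0^2-C\nn v_s\nn v_{s-1}.
\end{align*}

Up to sign and a factor $\delta$, each cross term has the form $\int\cL k\wedge\cL(v_i\vartheta)$, where $k$ is $e$ or $Ke$, and $\vartheta$ is $\tau_i$ or $\tau_i^\sharp$. Replacing $\cL(v_i\vartheta)$ by $(\cL v_i)\vartheta$ makes an error $\lesssim\nn e_s\nn v_{s-1}$. Since $k\wedge\vartheta=0$, the form $Z=\cL k\wedge\vartheta$ is a commutator as in \eqref{moser}, so $\|Z\|_1\lesssim\nn e_s$. One integration by parts gives $|\int(\cL v_i)Z|\lesssim\|v\|_{s-1}\nn e_s$. Thus all cross terms are $\lesssim\nn e_s\nn v_{s-1}$.

By one integration by parts, the right side of \eqref{id} is $\lesssim\|\eta\|_{s+1}\|\sigma\|_{s-1}$. Put $A=\nn e_{s-1}+\nn v_{s-1}$, so that $\|\sigma\|_{s-1}\lesssim A$. Summing over $\cL$ gives
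\[
\|e\|_s^2+\delta\|v\|_s^2\lesssim\big(\|e\|_s+\delta\|v\|_s+A+\|\eta\|_{s+1}\big)A .
\]
Hence
\begin{equation}\label{e}
\|e\|_s\lesssim A+\|\eta\|_{s+1}.
\end{equation}

Next we estimate $v$. As $d\sigma=0$, \eqref{H} says that $Yv_i$ is a coefficient applied to $de$, where $Y$ is taken in $D_i$. So for $\cL$ of length $s-2$,
\[
\|Y\cL v_i\|_0\lesssim\nn e_{s-1}+\nn v_{s-2},\qquad
\|Y\cL v_i\|_1\lesssim\nn e_{s}+\nn v_{s-1}.
\]
Set $N=\|e\|_s+\|v\|_{s-1}$ and $N'=\nn e_{s-1}+\nn v_{s-2}$. Lemma \ref{horm}, applied to $\cL v_i$, gives $\|v\|_{s-1}^2\lesssim N'(N+N')$. Since $A\le\|v\|_{s-1}+N'$, inequality \eqref{e} yields $N\lesssim\sqrt{NN'}+N'+\|\eta\|_{s+1}$. Therefore $N\lesssim N'+\|\eta\|_{s+1}$.

By interpolation, $N'\le\varepsilon N+C_\varepsilon|a|_{s+2}\|\sigma\|_0$ for every $\varepsilon>0$. So $N\lesssim\|\eta\|_{s+1}+|a|_{s+2}\|\sigma\|_0$, and the lemma follows.
\end{proof}

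\begin{prop}\label{inverse}
If $U$ is small enough, then $L_a$ is bijective for every $a\in U$, and
\[
\|L_a^{-1}\beta\|_{s-1}\lesssim\|\beta\|_s+|a|_{s+2}\|\beta\|_2\qquad(s\ge2).
\]
\end{prop}

\begin{proof}
We claim that, after shrinking $U$, the hypotheses of Lemma \ref{high} imply
\begin{equation}\label{low}
\|\sigma\|_0\lesssim\|\eta\|_3 .
\end{equation}
Otherwise there are $a_j\to a_0$ in $C^4$, numbers $\delta_j\in[0,1]$, and solutions with $\|\sigma_j\|_0=1$ and $\|\eta_j\|_3\to0$. By Lemma \ref{high} with $s=2$, the $\sigma_j$ are bounded in $H^1$. So a subsequence converges in $L^2$ to an exact form $\sigma\neq0$. Since $\int K_{\delta_j}\sigma_j\wedge\sigma_j=\int\eta_j\wedge\sigma_j\to0$, the $E$-component of $\sigma$ vanishes. By Lemma \ref{rigid}(1), $\sigma$ is a constant multiple of the form of $a_0$. That form is not exact, a contradiction. This proves \eqref{low}. With $\delta=0$ and $\eta=0$ it shows that $L_a$ is injective.

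Given $\beta\in B^4$, Hodge theory for a fixed metric gives $\eta$ with $d\eta=\beta$ and $\|\eta\|_{s+1}\lesssim\|\beta\|_s$. For $\delta>0$ the bilinear form $\int K_\delta\sigma\wedge\sigma'$ is coercive on the Hilbert space of exact $L^2$ forms. By the Lax--Milgram theorem there is an exact $\sigma_\delta$ such that $K_\delta\sigma_\delta-\eta$ is closed.

The operator $\sigma\mapsto(d\sigma,dK_\delta\sigma)$ has injective symbol. Indeed, if $\zeta\wedge\sigma=\zeta\wedge K_\delta\sigma=0$ with $\zeta\ne0$, then both forms are divisible by $\zeta$, so $K_\delta\sigma\wedge\sigma=0$ and $\sigma=0$. Hence $\sigma_\delta$ is smooth. Lemma \ref{high} and \eqref{low} give the stated bound for $\sigma_\delta$, uniformly in $\delta$. A subsequence converges smoothly, as $\delta\to0$, to a solution of $L_a\sigma=\beta$ with the same bound.
\end{proof}

\subsection{A stability result}

\begin{thm}\label{stab}
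Let $(g_0,\tau_0)$ be a twisted critical pair on a closed oriented $6$-manifold $M$. There are a $C^\infty$-neighborhood $\mathcal U$ of $g_0$ and an open cone $\mathcal C\subset H_3(M;\R)\setminus\{0\}$ containing $[T_{\tau_0}]$ such that the following hold for all $g\in\mathcal U$ and $h\in\mathcal C$.
\begin{enumerate}
\item The class $h$ contains exactly one real cycle of least mass. It is $T_\tau$ for a smooth twisted form $\tau$ that depends smoothly on $(g,h)$.
\item $T_\tau$ is calibrated by the smooth form $\phi=\Phi(g,\tau)$. Any measurable form $\psi$ of comass at most one with $\int\psi\wedge\tau=\M(T_\tau)$ equals $\phi$ almost everywhere.
\item Every locally normal current in an open subset of $M$ that is calibrated by $\phi$ is absolutely continuous. So $\phi$ calibrates no nonzero integral current and no $C^1$ submanifold, and $T_\tau$ is nowhere laminar.
\item The stable norm $\|\cdot\|_g$ is smooth on $\mathcal C$. Its Hessian at $h$ is positive semidefinite with kernel $\R h$.
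\end{enumerate}
\end{thm}

\begin{proof}
Choose closed forms $\chi(h)$, linear in $h$, with $[T_{\chi(h)}]=h$ and $\chi(h_0)=\tau_0$, where $h_0=[T_{\tau_0}]\neq0$. For $\sigma\in B^3$ define
\[
P(g,h,\sigma)=\big(g,\ h,\ d\Phi(g,\chi(h)+\sigma)\big)
\]
near $(g_0,h_0,0)$. By the Hodge decomposition, $B^3$ and $B^4$ are tame direct summands of spaces of smooth sections, so they are tame spaces. The map $P$ is a nonlinear differential operator, so it is smooth and tame. Its derivative is triangular, with diagonal entries the identity and $L_a$. By Proposition \ref{inverse} the derivative has a tame family of inverses. The family is continuous because $L_a^{-1}-L_{a'}^{-1}=L_a^{-1}(L_{a'}-L_a)L_{a'}^{-1}$.

Since $P(g_0,h_0,0)=(g_0,h_0,0)$, Theorem \ref{NM} gives a closed form $\tau(g,h)$ in the class $h$, smooth in $(g,h)$ near $(g_0,h_0)$, with $d\Phi(g,\tau)=0$. After shrinking the neighborhood, $(g,\tau)$ is a twisted critical pair. We prove (1)--(4) for these $h$. They then extend to the cone over them by scaling.

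The form $\phi$ calibrates $T_\tau$, which is therefore a minimizer. By regularity, a $3$-vector of mass one on which $\phi$ equals one is a convex combination of $\xi_1$ and $\xi_2$. So every current of locally finite mass calibrated by $\phi$ has the form $v_1\tau_1+v_2\tau_2$, with measures $v_i$. By Theorem \ref{ftc} and Lemma \ref{rigid}(1), any minimizer in $h$ is a multiple of $T_\tau$, hence equal to it. This proves (1). Lemma \ref{rigid}(2) and Remark \ref{noleaf} prove (3), since the mass measure of an integral $3$-current is singular with respect to volume.

For $\psi$ as in (2), $\psi(\vec\tau)$ equals the mass of $\vec\tau$ almost everywhere. So $\psi$ is a subgradient of the mass norm at $\vec\tau$. By Lemma \ref{reg}(1) that norm is differentiable there, with derivative $\phi$. This proves (2).

Finally, $\|h\|_g=\int m(g,\tau(g,h))$ is smooth in $h$. Let $\sigma$ be the derivative of $\tau$ in a direction $h'$. It is closed and lies in the class $h'$. The second derivative of $\tau$ in that direction is exact, and $\phi$ is closed. Hence the second derivative of the stable norm is $\int K\sigma\wedge\sigma\ge0$. If it vanishes, then $\sigma$ has no $E$-component. By Lemma \ref{rigid}(1), $\sigma\in\R\tau$, and so $h'\in\R h$. The converse follows from homogeneity. This proves (4).
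\end{proof}

\subsection{Some results}

Proposition \ref{torus} and Theorem \ref{stab} together give our main theorem.

\begin{thm}\label{main}
Every $C^\infty$-neighborhood of a flat metric on $T^6$ contains a nonempty open set $\mathcal U$ of metrics with the following property. There is a nonempty open cone $\mathcal C\subset H_3(T^6;\R)$ such that (1)--(4) of Theorem \ref{stab} hold for all $g\in\mathcal U$ and $h\in\mathcal C$.
\end{thm}

\begin{rem}
Rational classes are dense in $\mathcal C$, and they behave exactly like the others. No small change of a metric in $\mathcal U$ produces a leaf, a corner of the stable norm, or a flat piece of its unit sphere in $\mathcal C$.
\end{rem}

The fundamental group plays no role in this phenomenon, as the next example shows.

\medskip
\noindent\textbf{Example.}
Let $M=SU(2)\times SU(2)$, with Lie algebra $\R^3\oplus\R^3$ and the cross product on each summand. Let $g_\mu$ be the left-invariant metric $|x|^2+|x'|^2+2\mu\langle x,x'\rangle$, so that $g_0$ is a product of round metrics. Let $\phi$ be the sum of the volume forms of the two factors. It is closed.

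By Lemma \ref{reg}, for small $\mu$ the function $\phi$ on the Grassmannian has one nondegenerate local maximum near each factor, and it is smaller elsewhere. The diagonal $SO(3)$ and the exchange of the factors preserve $\phi$ and $g_\mu$. Hence the two maxima have the same value. They are attained on $\xi_1=\bigwedge_j(e_j,ye_j)$ and $\xi_2=\bigwedge_j(ye_j,e_j)$, for a small number $y$. This $y$ is a critical point of $(1+y^3)(1+2\mu y+y^2)^{-3/2}$, so $y\ne0$ when $\mu\neq0$.

The brackets of vectors in the first plane span the vectors $(e_j,y^2e_j)$, which are transverse to that plane. Left-invariant fields are divergence free. So, up to a common sign, the boundaries of the left-invariant currents $\xi_1$ and $\xi_2$ are
\[
(y-y^2)\sum_j(e_j,0)\wedge(0,e_j)\qquad\text{and}\qquad(y^2-y)\sum_j(e_j,0)\wedge(0,e_j).
\]
Thus $\xi_1+\xi_2$ is the current of a closed twisted form $\tau$. The pair $(g_\mu,\tau)$ is regular, and $\Phi(g_\mu,\tau)$ is a constant multiple of $\phi$. So it is a twisted critical pair. By Theorem \ref{stab}, the conclusion of Theorem \ref{main} also holds near the round product metric on $S^3\times S^3$.

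\section{Singular case}

We now turn to the remaining degrees. Here the calibration comes from a K\"ahler form, and it is the support of the minimizer that leaves no room for a leaf.

\subsection{A lemma}

The following is Wermer's construction \cite{We}, carried out in the projective plane. Positive currents on sets of this kind go back to Duval and Sibony \cite{DS}.

\begin{lem}\label{wermer}
There is a compact set $W\subset\mathbb{CP}^2$ that supports a closed positive $(1,1)$-current of degree one and contains no holomorphic disc.
\end{lem}

\begin{proof}
Let $a_1,a_2,\dots$ be distinct and dense in $\mathbb C$. For positive numbers $\epsilon_i$ with $\epsilon_i(1+|a_i|)^{1/2}\le4^{-i}$, put
\[
W=\Big\{[z_0:z_1:y]\ :\ y=\sum_i\pm\epsilon_i\sqrt{z_0(z_1-a_iz_0)}\Big\},
\]
all choices of signs being allowed. Stopping the sum at $i=j$ defines an algebraic curve $S_j$ of degree $2^j$. These curves converge to the compact set $W$ in the Hausdorff distance. So any weak limit of $2^{-j}[S_j]$ is a closed positive current of degree one supported in $W$.

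The set $W$ has only one point with $z_0=0$. We work in the chart $z_0=1$, $z_1=z$, and choose the $\epsilon_i$ inductively. The $2^j$ branches of $S_j$ are distinct outside a finite set of values of $z$. Take a circle $\Gamma_j$ about $a_j$, of radius less than $1/j$, whose closed disc contains none of $a_1,\dots,a_{j-1}$. We can arrange that over $\Gamma_j$ the branches are at mutual distance greater than some $3\eta_j>0$. Require the later $\epsilon_i$ to be so small that $\sum_{i>j}\epsilon_i|z-a_i|^{1/2}<\eta_j$ on $\Gamma_j$.

A continuous function on $\Gamma_j$ with graph in $W$ would stay within $\eta_j$ of a single continuous branch of $S_j$. This is impossible, because each branch changes to another after one turn around $a_j$. Every open disc contains some $\Gamma_j$. So $W$ contains no graph of a continuous function on a disc. Finally, each vertical fiber of $W$ is covered by $2^j$ discs of radius $O(4^{-j})$, so it has no interior. Hence $W$ contains no holomorphic disc.
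\end{proof}

\subsection{All intermediate degrees}

\begin{thm}\label{all}
Let $2\le k\le n-2$. There are a closed Riemannian $n$-manifold and a nonzero integral class in its $k$-th real homology in which every real cycle of least mass is nowhere laminar.
\end{thm}

\begin{proof}
Let $M=\mathbb{CP}^2\times S^{k-2}\times S^{n-k-2}$, where a factor of dimension zero is read as a point. Let $g$ be the product metric, $\omega$ the Fubini--Study form, and $\phi=\omega\wedge\vol_{S^{k-2}}$. This is a calibration. The planes it calibrates are the products of a complex line with the tangent space of $S^{k-2}$ \cite[II.7.10]{HL2}.

As in \cite[\S3.4]{Zh}, we use a conformal factor to cut down the set where the comass equals one. Take a smooth $f\ge0$ on $\mathbb{CP}^2$ that vanishes exactly on the set $W$ of Lemma \ref{wermer}, and put $\hat g=(1+f)g$. The comass of $\phi$ for $\hat g$ is $(1+f)^{-k/2}$. So $\phi$ still calibrates the product of the current of Lemma \ref{wermer} with $S^{k-2}$ and a point. By Theorem \ref{ftc}, it calibrates every $\hat g$-minimizer in the class $[\mathbb{CP}^1\times S^{k-2}]$.

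A $C^1$ submanifold calibrated by $\phi$ for $\hat g$ would project, with constant rank two, locally onto a holomorphic curve in $W$. There is no such curve, so Remark \ref{noleaf} finishes the proof.
\end{proof}

Thus minimizers are laminar on all closed Riemannian $n$-manifolds only in the two classical degrees $k=1$ and $k=n-1$, among $1\le k\le n-1$.

\medskip
\noindent\textbf{Question.}
Theorem \ref{all} makes no claim about nearby metrics. Is there an open set of metrics for which the minimizers in some two-dimensional class are nowhere laminar?

\end{document}
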